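\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1.05in]{geometry}
\usepackage[hidelinks]{hyperref}
\renewcommand{\paragraph}[1]{\par\addvspace{4pt}\noindent\textbf{#1}\enspace\ignorespaces}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathcal G}
\DeclareMathOperator{\NS}{NS}

\title[Conics on smooth quartic surfaces]{Conics on smooth quartic surfaces and integral lattices of minimum three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a smooth complex quartic surface contains at most $800$ conics, reducible ones included. An example of Degtyarev shows that this is sharp. The bound follows from a theorem on positive definite integral lattices of rank nineteen and minimum three. Such a lattice has at most $896$ minimal vectors, and if it has more than $800$, its reduction modulo two contains a totally isotropic subspace of dimension eleven. We place the lattice in a section of a unimodular lattice of rank twenty-two. A cubic inequality excludes every ambient lattice with a characteristic vector of square six, and a theorem of Elkies then leaves seven root systems to examine. These are treated by orbit bounds and a binary evaluation code. No machine computation is used.
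\end{abstract}
\maketitle

\section{Introduction}
A \emph{conic} in $\PP^3$ is a smooth plane curve of degree two or a union of two distinct coplanar lines. Write $C(Y)$ for the number of conics on a smooth complex quartic surface $Y\subset\PP^3$. Write $s(n)$ for the largest number of vectors of square three in a positive definite integral lattice of rank $n$ with no vector of square one or two.

\begin{theorem}[Main results]\label{thm:main}
One has
\[
\max_Y C(Y)=800,\qquad s(19)=896 .
\]
The first maximum is unchanged if only smooth conics are counted.
\end{theorem}

Both upper bounds come from Theorem~\ref{thm:lattice}. Section~\ref{sec:reduction} reduces that theorem to seven unimodular lattices, and Sections~\ref{sec:golay}--\ref{sec:rest} treat them in turn.

The corresponding maximum for lines is $64$, a result that goes back to Segre~\cite{Segre}. For conics, Barth and Bauer~\cite{BB} found quartics with $352$, Bauer~\cite{Bauer} reached $432$, and Degtyarev~\cite{D800} constructed a smooth quartic with $800$ smooth conics. Degtyarev proved that $800$ is optimal among the Kummer quartics whose sixteen Kummer curves are conics~\cite{DK}, and conjectured that it is optimal in general. The best general upper bound that we know of is $5016$, quoted in~\cite{D800} and credited there to Str\o mme. For sextic $K3$ surfaces in $\PP^4$ the maximum is $285$~\cite{D6}. The numbers $s(n)$ were studied by Martinet and Venkov~\cite{MV}. Large examples are known among the sections of the shorter Leech lattice~\cite{PP}, and our contribution to the second equality is the upper bound.

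The method is adapted from the determination of the maximum numbers of equiangular lines in dimensions $18$--$20$ by Djaljapayan, Liao and Yu~\cite{DLY}. They embed a configuration, not necessarily primitively, in a unimodular lattice with three extra dimensions, and bound the resulting section one Weyl orbit at a time. We take from them this scheme, the generic height function vanishing on the section, and the reduction of the normal space modulo two. Embeddings in Niemeier lattices were used earlier to count curves on $K3$ surfaces, for instance in~\cite{D6,D800}. The main new step is to work in an odd lattice of rank twenty-two and to use its characteristic vectors (Lemma~\ref{lem:shadow}). This replaces a machine enumeration by the short list of Elkies~\cite{Elkies}.

\subsection{Unimodular extension}
The following lemma is known~\cite{CSV}. The proof is that of~\cite[Lemma~1.2]{DLY}, applied to $\Z^{22}$.

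\begin{lemma}\label{lem:extension}
A positive definite integral lattice $\Lambda$ of rank at most $19$ is contained in a positive definite unimodular lattice of rank $22$.
\end{lemma}
\begin{proof}
By Meyer's theorem, a positive definite rational form in at least four variables represents every positive rational number. Hence an orthogonal basis of $\Lambda\otimes\Q$ can be placed in $\Q^{22}$ one vector at a time. Put $A=(\Z^{22}+\Lambda)^*\subseteq\Z^{22}$ and $U=A+\Lambda$. Then $U$ is integral of rank $22$. An element of $U^*\subseteq A^*$ has the form $u+v$ with $u\in\Z^{22}$ and $v\in\Lambda$. Here $u$ pairs integrally with $\Lambda$, so $u\in A$. Thus $U^*=U$.
\end{proof}

\subsection{Conics as lattice vectors}
We use the standard facts on $K3$ surfaces in~\cite{Huybrechts}. A subspace of $\Lambda/2\Lambda$ is \emph{totally isotropic} if the inner product modulo two vanishes on it.

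\begin{lemma}\label{lem:conics}
For every smooth quartic $Y$ there is a positive definite integral lattice $\Lambda$ of rank at most $19$ with the following properties. It has no vector of square one or two, it has at least $C(Y)$ vectors of square three, and every totally isotropic subspace of $\Lambda/2\Lambda$ has dimension at most ten.
\end{lemma}
\begin{proof}
The lattice $H^2(Y,\Z)$ is even unimodular of rank $22$, and the hyperplane class $h$ is primitive with $h^2=4$. The classes $a$ with $a\cdot h$ even form a sublattice of index two. Adjoining $h/2$ to it gives a unimodular lattice in which $h/2$ has square one. The orthogonal complement
\[
 I=\{a-\tfrac14(a\cdot h)h: a\cdot h\text{ even}\}
\]
is therefore unimodular of rank $21$. Let $\Lambda=I\cap(\NS(Y)\otimes\Q)$ with the sign of the form reversed. It is positive definite by the Hodge index theorem and has rank at most $19$. It is primitive in $I$, so $\Lambda/2\Lambda$ embeds in the nondegenerate space $I/2I$ of dimension $21$. This proves the last assertion.

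Each vector of $\Lambda$ comes from a unique $a\in\NS(Y)$ with $a\cdot h\in\{0,2\}$, and its square is $-a^2$ or $1-a^2$, respectively. Square two would mean $a\cdot h=0$ and $a^2=-2$. Then $a$ or $-a$ is effective by Riemann--Roch, which is impossible as $h$ is ample. Square one would mean $a\cdot h=2$ and $a^2=0$. Then $a$ is the class of a smooth conic, of two distinct lines, or of a double line. All these have negative square.

A conic has $a\cdot h=2$ and $a^2=-2$, so it gives a vector of square three. It meets each of its components negatively, so it is the only effective divisor in its class.
\end{proof}

\section{Statement and reduction to seven lattices}\label{sec:reduction}
Let $\Lambda$ be a positive definite integral lattice of rank at most $19$ with no vector of square one or two. Let $X$ be its set of vectors of square three. An \emph{axis} is a pair $\pm x$, and $N=|X|/2$ is the number of axes of $X$. A \emph{root} is a vector of square two. No two elements of $X$ differ by a root, so elements on distinct axes have inner product $0$ or $\pm1$.

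\begin{theorem}\label{thm:lattice}
One has $N\le448$. If $N>400$, then $\Lambda/2\Lambda$ contains a totally isotropic subspace of dimension eleven.
\end{theorem}

The subspace will be obtained from the following property.
\begin{equation}\label{eq:even}
\parbox{0.8\linewidth}{$\Lambda$ has a primitive sublattice $M$ of rank $16$, and $M$ has a sublattice $M_0$ of index at most $32$ in which all inner products are even.}
\end{equation}
Indeed, the image of $M_0$ in $M/2M\subseteq\Lambda/2\Lambda$ is then totally isotropic of dimension at least eleven. From now on fix a unimodular lattice $U\supseteq\Lambda$ of rank $22$.

\subsection{Short characteristic vectors}
A vector $\chi\in U$ is \emph{characteristic} if $(\chi,u)\equiv u^2\pmod2$ for all $u\in U$. Its square is congruent to $22$ modulo $8$.

\begin{lemma}\label{lem:shadow}
If $U$ has a characteristic vector of square six, then $N\le397$.
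\end{lemma}
\begin{proof}
Put $w=\chi/2$, so $w^2=3/2$. Orient each axis so that $(w,x)$ is $1/2$ or $3/2$. For the second value, the vectors $x-w$ have square $3/2$ and mutual inner products at most $-1/2$. The square of their sum shows that there are at most four.

Let $N'$ axes take the first value, and assume $N'>0$. Let $y$ be the projection of $w$ on the span of $X$, and put $c=1/(4y^2)\ge1/6$. The vectors $x-y/(2y^2)$ lie in a space of dimension $18$, have square $3-c$, and have inner products $p=(x,x')-c$. Sum over all ordered pairs, including $x=x'$. Positivity of the Gegenbauer polynomials~\cite{DGS77} gives
\[
 \sum p\ge0,\qquad \sum p^2\ge\frac{(3-c)^2}{18}N'^2,\qquad
 \sum p^3\ge\frac{3(3-c)^2}{20}\sum p .
\]
The number $(p+c)^3-(p+c)$ equals $24$ for $x=x'$ and zero otherwise. Therefore
\[
 24N'\ge\frac{63c^2-18c+7}{20}\sum p+\frac{c(7c^2-6c+3)}6N'^2 .
\]
The first coefficient is positive. The second increases with $c$ and equals $79/1296$ at $c=1/6$. Hence $N'\le31104/79<394$.
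\end{proof}

Write $U=\Z^{22-n}\perp U_0$, where $U_0$ has rank $n$ and no vector of square one. By the lemma we may assume that every characteristic vector of $U_0$ has square at least $n-8$. Elkies~\cite{Elkies} proved that a nonzero unimodular lattice of rank $n\le22$ with these two properties is one of thirteen lattices. Their root systems are
\[
\begin{array}{c|cccccc|ccccc}
n&8&12&14&15&16&17&18&19&20&21&22\\\hline
&E_8&D_{12}&E_7^2&A_{15}&D_8^2&A_{11}E_6&A_9^2,\ D_6^3&A_7^2D_5&A_5^4,\ D_4^5&A_3^7&A_1^{22}
\end{array}
\]
Each is the only unimodular lattice of its rank with that root system and no unit vector~\cite[Chapter~16]{CS}. We may therefore use any glue code that produces such a lattice.

\subsection{Unit vectors}
Let $X_0=X\cap U_0$ have $N_0$ axes and span dimension $d$.

\begin{lemma}\label{lem:units}
If $d=19$, then $\Lambda\subseteq U_0$. If $d=18$, then $N\le N_0+36$. If $d\le17$, then $N\le393$.
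\end{lemma}
\begin{proof}
The first assertion is clear. For the others, remove the vectors of $X$ not orthogonal to a unit vector $e\in U$, taking one $e$ at a time. Suppose that the current set spans dimension $j$ and that $e$ has projection $y\ne0$ on this span. For $(x,e)=1$, the vectors $x-y/y^2$ have equal lengths and nonpositive mutual inner products, and they lie in dimension $j-1$. So at most $\max\{1,2(j-1)\}$ axes are removed, and the dimension drops. In total we remove at most $36$ axes if $d=18$, at most $70$ if $d=17$, and at most $343-d(d-1)$ in general.

A set of lines in $\R^d$ with cosines $0$ and $1/3$ has at most $8d(d+2)/(25-d)$ members when $d<25$~\cite{DGS75}. This is $323$ for $d=17$ and at most $d^2$ for $d\le16$.
\end{proof}

It remains to prove Theorem~\ref{thm:lattice} for the type $A_1^{22}$, and to prove the following.

\begin{proposition}\label{prop:six}
Let $U_0$ be one of the six lattices above with $18\le n\le21$. If $d=18$, then $N_0\le364$. If $d=19$, then either $N_0\le400$, or $N_0\le448$ and \eqref{eq:even} holds.
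\end{proposition}

\subsection{Cells and common height}
Let $K$ be the orthogonal complement of $X_0$ in $U_0\otimes\R$, put $\rho=\dim K=n-d$, and let $\pi$ be the projection onto $K$. The vectors of square three in $U_0$ are the shortest vectors in the glue classes of minimum three. Those in one class form a product $O$ of orbits of minuscule weights, one for each component on which the class is nonzero. We call the axes of $O\cup-O$ a \emph{cell}, and write $N(O)$ for the number of them in $X$. Join two points of $O$ when they differ by a root. This graph is the Cartesian product of the graphs on the factors, and $X\cap O$ is an independent set.

For $t\in K$, the \emph{height} of a weight $p$ is $(t,p)$. The heights of the entries of any $x\in X_0$ sum to zero. A component is \emph{active} if $t$ has nonzero projection on it. We call $t$ \emph{generic} if it is orthogonal to no nonzero vector of the form $\pi p$ or $\pi p\pm\pi p'$, where $p,p'$ are minuscule weights.

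The first bound concerns cells with three factors $P_i=\{\pm e_1,\ldots,\pm e_\nu\}$, each a copy of the vector class of $D_\nu$. Let $z_i$ count the weights of height zero in $P_i$, and put $m_i=2\nu-z_i$. Let $Z_{ij}\le m_im_j/2$ count the pairs in $P_i\times P_j$ with opposite nonzero heights.

\begin{lemma}\label{lem:cross}
For such a cell the following bounds hold, in any ordering of the factors.
\begin{enumerate}
\item[(a)] If $z_3=0$, then $N(O)\le2\nu^2$.
\item[(b)] If $m_3=0$, then $N(O)\le z_1z_2+m_1m_2/2$.
\item[(c)] Put $n_k=\min\{2Z_{ij},z_km_i,z_km_j\}$, where $\{i,j,k\}=\{1,2,3\}$. Then
\[
 2N(O)\le2z_1z_2+\sum_k\Bigl(n_k+\frac{m_im_j}4-\frac{Z_{ij}}2\Bigr)
 \le2z_1z_2+\sum_k\frac{m_im_j+3n_k}4 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Here $O=-O$, so $|X\cap O|=2N(O)$. Two entries have at most two completions to a vector of $X$, and two completions must be opposite, hence of height zero. This gives (a) and (b).

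At most $2z_1z_2$ vectors have three zero heights, and at most $n_k$ have a zero height only in position $k$. A vector with no zero height contains two pairs of entries whose heights have opposite signs and nonzero sum. There are $\sum(m_im_j/2-Z_{ij})$ such pairs, and each has at most one completion. This proves the first inequality in (c). The second follows from $Z_{ij}\ge n_k/2$.
\end{proof}

Substituting $2Z_{ij}\le m_im_j$ in (c) gives the following upper bounds for $2N(O)$.
\begin{equation}\label{eq:table}
\begin{gathered}
\begin{array}{c|cccc}
z_1z_2z_3&222&224&244&444\\\hline
\nu=3&38&34&36&44
\end{array}\\[4pt]
\begin{array}{c|cccccccccc}
z_1z_2z_3&222&224&226&244&246&266&444&446&466&666\\\hline
\nu=4&62&59&56&62&54&52&80&64&68&84
\end{array}
\end{gathered}
\end{equation}

\subsection{A ratio bound for sections}\label{sec:ratio}
The second bound refines Hoffman's ratio bound~\cite{BH}. Suppose that all components have type $A_{v-1}$. Up to sign, a factor of $O$ consists of the centered indicators of the $k$-subsets of a $v$-set, with $k\le v/2$. Its graph is the Johnson graph, of valency $k(v-k)$ and least eigenvalue $-k$. Put $\kappa=\sum k(v-k)$ and $\tau=\sum k$, summed over the factors. Let $n_O$ be the number of axes in the cell, and let $\mathbb E$ denote the mean over $O$.

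\begin{lemma}\label{lem:ratio}
Let $\phi=\sum_{\lambda<\kappa+\tau}\phi_\lambda$, where $\phi_\lambda$ is an eigenfunction of the Laplacian of $O$ with eigenvalue $\lambda$. If $\phi=1$ on $X\cap O$, then
\begin{equation}\label{eq:ratio}
 N(O)\le n_O\,\tau\sum_\lambda\frac{\mathbb E\,\phi_\lambda^2}{\kappa+\tau-\lambda}.
\end{equation}
\end{lemma}
\begin{proof}
Let $A$ be the adjacency matrix and $f$ the indicator of $X\cap O$. The matrix $A+\tau I$ is positive semidefinite, and $f^{\mathsf T}(A+\tau I)f=\tau|X\cap O|$. Apply Cauchy's inequality for this form to $f$ and $\sum\phi_\lambda/(\kappa+\tau-\lambda)$, whose pairing is $|X\cap O|$.
\end{proof}

We use $\phi(x)=x^{\mathsf T}Qx$ for a symmetric operator $Q$. Under the Weyl group, the symmetric operators split into those that are scalar on each component and pairwise nonisomorphic irreducible pieces of three kinds. Put $a_k=k(v-k)/(v(v-1))$, so that $\mathbb E\,pp^{\mathsf T}=a_kI$ on a factor. Counting subsets gives the following data, with the Frobenius norm on $Q$.
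\[
\begin{array}{cl|c|c}
&\text{form of }Q&\lambda&\mathbb E\,\phi^2/\|Q\|^2\\\hline
\text{(i)}&\text{blocks between two components}&2v&2a_ka_{k'}\\
\text{(ii)}&\text{compression of a traceless diagonal matrix}&v&(v-2k)^2a_k/(v(v-2))\\
\text{(iii)}&\text{zero diagonal and zero row sums}&2v-2&2\binom{v-4}{k-2}/\binom vk
\end{array}
\]
In (ii) and (iii), $Q$ is given by a $v\times v$ matrix on one component.

Let $\Psi(Q)$ be the sum of the right side of \eqref{eq:ratio} over all cells. It is an invariant quadratic form, so the pieces are $\Psi$-orthogonal. Put $b=\Psi(I/3)$. In our two applications all components occur in the cells in the same way, so $I$ is $\Psi$-orthogonal to the traceless operators. Suppose that $\Psi(Q)\le c\|Q\|^2$ for traceless $Q$. Taking $Q=I/3-\gamma\pi$ gives $N_0\le b(1-3\gamma\rho/n)^2+c\gamma^2\rho(n-\rho)/n$. Minimizing over $\gamma$, we obtain
\begin{equation}\label{eq:global}
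 \frac1{N_0}\ge\frac1b+\frac{9\rho}{c\,n(n-\rho)} .
\end{equation}

\section{The binary Golay model}\label{sec:golay}
Take the words of the extended Golay code that agree in two fixed positions, and delete those positions. This gives a self-dual $[22,11,6]$ code $\G$. The lattice of type $A_1^{22}$ is
\[
 U=\{z/\sqrt2: z\in\Z^{22},\ z\bmod2\in\G\}.
\]
We identify binary words with their supports. The $77$ words of weight six are the \emph{hexads}. They form $S(3,6,22)$, and two of them meet in zero or two points~\cite[Chapters~10--11]{CS}. The vectors of square three are the sign vectors on hexads, divided by $\sqrt2$. Let $N(H)$ count the axes of $X$ on the hexad $H$.

\subsection{Incidence counts}
Let $a(S)$ and $m(S)$ count the hexads disjoint from and contained in a set $S$. Inclusion--exclusion gives $a(S)=56,40,28$ for $|S|=1,2,3$, and $a(S)\le20$ for $|S|\ge4$. Cauchy's inequality for the point degrees gives $36m^2/|S|\le6m+2m(m-1)$ for $m=m(S)$. Hence
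\begin{equation}\label{eq:inside}
 m(S)\le\frac{2|S|}{18-|S|}\qquad(|S|<18).
\end{equation}
For $|S|=12,14,15,16$ the bounds are $4,7,10,16$.

A word $c\in\G$ of weight $w$ meets each hexad in $j=0,2,4$ or $6$ points. Summing $(2-j)(4-j)(6-j)$ over the hexads gives $48a(c)=3696-693w+45w(w-1)-w(w-1)(w-2)$. For the nonzero weights of $\G$ this reads
\[
\begin{array}{c|rrrrrrr}
w&6&8&10&12&14&16&22\\\hline
a(c)&16&7&2&0&0&1&0
\end{array}
\]

For any word $y$, let $\omega(y)$ count the hexads meeting $y$ oddly. The doubly punctured Golay code has covering radius at most three. It contains $\G$ with index two, and its words outside $\G$ meet every hexad oddly. Sets of size $0,1,2,3$ have $\omega=0,21,32,37$. Therefore
\begin{equation}\label{eq:omega}
 \omega(y)\in\{21,32,37,40,45,56,77\}\qquad(y\notin\G),
\end{equation}
and $\omega(y)=21$ only if $y$ is congruent modulo $\G$ to a single point.

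\subsection{Sixteen hexads}
\begin{lemma}\label{lem:sixteen}
If the sixteen hexads disjoint from a hexad $H_0$ carry at least $209$ axes of $X$, then \eqref{eq:even} holds.
\end{lemma}
\begin{proof}
Equality holds in \eqref{eq:inside} for the complement $S$ of $H_0$. So each point of $S$ lies in six of these hexads, and any two of them meet. Let $g_i\ne0$ be the image of the root $\sqrt2e_i$ in $U/\Lambda$. Changing the sign in position $i$ changes the image of a vector by $\pm g_i$.

An independent set of size four in a three-cube is a parity class. If all its elements have the same image, the three $g_i$ are equal and have order two. Thus $N(H)\le12$ unless all six $g_i$ on $H$ are one element of order two, and always $N(H)\le16$. Since $4\cdot16+12\cdot12=208$, at least five hexads are of the latter kind. They share the same element $g$, and by \eqref{eq:inside} they cover at least thirteen points.

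Suppose $g_i\ne g$ for some $i\in S$. Each of the six hexads through $i$ contains a point $j$ with $g_j=g$. The four sign choices at $i,j$ give distinct images, so these hexads have $N(H)\le8$. The total is then at most $208$, a contradiction.

Let $M$ consist of the vectors of $\Lambda$ supported on $S$. We have shown that $M\cap\sqrt2\Z^{16}=\sqrt2D_{16}$. The quotient of $M$ by this lattice embeds in the six-dimensional subcode of $\G$ supported on $S$. Let $M_0$ consist of the vectors of $M$ whose word is $0$ or $S$. Its index is at most $32$. A vector with word $S$ has even square and pairs evenly with $\sqrt2D_{16}$, so all inner products in $M_0$ are even.
\end{proof}

\subsection{The evaluation code}
Call a coordinate \emph{unused} if it vanishes on $X$. If three coordinates are unused, let $H_0$ be the hexad through them. Then $X$ lies on the sixteen hexads disjoint from $H_0$ and on twelve others, which carry at most $192$ axes. So $N\le448$, and Lemma~\ref{lem:sixteen} applies if $N>400$.

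Assume now that at most two coordinates are unused. Choose a rational three-dimensional space $K'\perp X$ containing the unused coordinate vectors. Let $B\subset\F_2^{22}$ be the reduction of $K'\cap\Z^{22}$, which has dimension three. Call a hexad \emph{live} if it meets every word of $B$ evenly, and let $L$ count the live hexads. Only live hexads carry vectors of $X$. In particular, a word of $B$ with $\omega=21$ is congruent to an unused coordinate.

\begin{lemma}\label{lem:hexad}
Let $B'$ be a subspace of $B$ with support $S$, and let its restriction to a live hexad $H$ have dimension $k$. Then $N(H)\le2^{4-k}$ if $H\not\subseteq S$, and $N(H)\le2^{4-k}+2$ if $H\subseteq S$.
\end{lemma}
\begin{proof}
Write the signs as $\varepsilon_i=1-2y_i$. For $t\in K'\cap\Z^{22}$, the equation $\sum t_i\varepsilon_i=0$ fixes $\sum t_iy_i$ modulo two. So $y$ lies in an affine space of size $2^{6-k}$. If $H\not\subseteq S$, this space is stable under a change of one sign, and at most half of it is used.

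Let $H\subseteq S$. The case $k=3$ is immediate. If $k=1$, some $t$ is nonzero on all of $H$, and the Littlewood--Offord bound~\cite{Erdos} allows at most $\binom63=20$ vectors.

If $k=2$, the nonzero restricted words have weights $4,4,4$ or $2,4,6$. In both cases there are two points $i,j$ at which all these words agree, such that $\{i,j\}$ is not one of the words. Choose $t$ odd at $i,j$. Eight of the sixteen sign vectors have $\varepsilon_i\varepsilon_jt_it_j>0$. Changing both signs pairs these eight and changes the height. So at most twelve vectors are used.
\end{proof}

Put $B_0=B\cap\G$ and $\delta=\dim B/B_0$. For $\delta\ge1$, the sum of $\omega$ over the nonzero classes of $B/B_0$ equals $2^{\delta-1}(77-L)$.

\paragraph{The case $\delta=3$.}
At most two classes have $\omega=21$, so the sum is at least $202$ and $L\le26$. The support of $B$ has at least four points, since otherwise three coordinates would be unused. A hexad meeting it has $N(H)\le10$. Hence $N\le260+6\cdot20=380$.

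\paragraph{The case $\delta=2$.}
Let $B_0=\{0,c\}$. Suppose first that at most one coordinate is unused. The three values of $\omega$ have even sum, which by \eqref{eq:omega} is at least $21+32+37$. So $L\le32$, and Lemma~\ref{lem:hexad} gives
\[
 N\le256+8a(c)+2\min\{32,m(c)\}.
\]
This is $386$ if $c$ is a hexad and at most $376$ otherwise.

Suppose that $u,v$ are unused. Then $A=c\setminus\{u,v\}$ belongs to $B$, and $X$ lies on the forty hexads avoiding $u,v$. Therefore
\[
 N\le320+8a(A\cup\{u,v\})+2m(A).
\]
For $|A|=5$ this is at most $320+80$, and for $6\le|A|\le14$ it is at most $320+56+14$, by \eqref{eq:inside}. For $|A|\ge15$ it is at most $320+2\cdot40$. If $|A|=4$, then $c$ is a hexad. The $24$ hexads that avoid $u,v$ and meet $A$ carry at most $192$ axes. So $N\le448$, and Lemma~\ref{lem:sixteen} applies if $N>400$.

\paragraph{The case $\delta=1$.}
Let $c_1,c_2,c_3$ be the nonzero words of $B_0$, of weights $w_1\le w_2\le w_3$, and let $S$ be their union. Then $|S|$ is even, $w_1+w_2+w_3=2|S|$, and $w_1+w_2\ge|S|$. A hexad with restricted dimension $k$ is disjoint from $2^{2-k}$ words of $B_0$. Hence
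\[
 N\le4L+4\sum_ia'(c_i)+2m'(S),
\]
where the primes restrict the counts to live hexads. Either $L\le45$, or $L=56$ and the live hexads are those avoiding an unused coordinate $u$.

The sum of two hexads is not a hexad, so $\sum a(c_i)\le39$. If $|S|\le14$, this gives $N\le224+156+14=394$. If $|S|\ge16$, then $\sum a(c_i)\le21$. For $L\le45$ we get $N\le180+84+90$. For $L=56$ and $|S|\le20$ we have $m'(S)\le40$, and $N\le224+84+80$.

There remains $L=56$ and $|S|=22$. If $w_1\ge8$, then $w_2\ge12$ and $\sum a(c_i)\le9$. If $w_1=6$, the weights are $6,16,22$, and $c_2$ is the complement of $c_1$. Then $\sum a'(c_i)$ is $16$ if $u\in c_1$ and $10+1$ otherwise. In every case $N\le224+64+112=400$.

\paragraph{The case $\delta=0$.}
Let $S$ be the support of $B$, and let $\alpha$ be the sum of $a(c)$ over its seven nonzero words. Lemma~\ref{lem:hexad} gives $N\le154+2\alpha+2m(S)$, so we need $\alpha+m(S)\le123$.

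Any three hexads are linearly independent, so $B$ contains at most four hexads. If it contains at least three, then $|S|\le18$ and $\alpha+m(S)\le85+20$. Otherwise $\alpha\le67$, which suffices when $|S|\le21$, since then $m(S)\le56$.

Let $|S|=22$. We show that $\alpha\le43$. Suppose $B$ contains exactly two hexads. The four words outside their span contain the complement of their union. This gives $\alpha\le32+7+4$ if the hexads meet, and $\alpha\le32+0+8$ if they do not. Suppose $B$ contains at most one hexad. The seven weights sum to $88$, so at most four of them are at most eight, and $\alpha\le16+21+6$.

This proves Theorem~\ref{thm:lattice} for the type $A_1^{22}$.

\section{The type \texorpdfstring{$A_3^7$}{A3 (seven copies)}}\label{sec:A3}
The glue is a self-dual code over $\Z/4\Z$. An odd entry contributes $3/4$ to the minimum of a class, and an entry $2$ contributes $1$. The reduction modulo two is thus doubly even, and its dual has minimum weight at least three. So these are the simplex and Hamming codes.

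Identify the components with the points of the Fano plane, and call the complement of a line a \emph{block}. There is one cell on each block and one on each line. In the coordinates of $D_3=A_3$, a block cell is a product of four tetrahedra with vertices among $(\pm\frac12,\pm\frac12,\pm\frac12)$. A line cell is a product of three octahedra $\{\pm e_1,\pm e_2,\pm e_3\}$.

\subsection{Dimension eighteen}
The coefficient $n_O\tau/(\kappa+\tau-\lambda)$ in \eqref{eq:ratio} is $1024/(16-\lambda)$ for a block and $648/(18-\lambda)$ for a line. Hence $b=7\cdot64+7\cdot36=700$. On the pieces (i), (ii), (iii), the ratio $\Psi(Q)/\|Q\|^2$ is
\[
 2\cdot\frac{128}8+\frac{324}5\cdot\frac29=\frac{232}5,\qquad
 4\cdot\frac{256}3\cdot\frac18=\frac{128}3,\qquad 3\cdot\frac{54}3=54 .
\]
For scalars $q_i$ on the components with $\sum q_i=0$, we have $\Psi(Q)=144\sum q_i^2=48\|Q\|^2$. So \eqref{eq:global} holds with $c=54$. For $\rho=3$ it gives $1/N_0\ge1/700+1/756$, whence $N_0\le363$.

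\subsection{Cell capacities}
Now let $d=19$, so $\rho=2$. For $t\in K$ and an active component, let $\sigma$ be the sum of the squared multiplicities of the heights on a tetrahedron. Let $\mu$ and $z$ count the weights of height zero on a tetrahedron and on the octahedron. Up to scale, order and signs, the projection $(1,1,1)$ of $t$ gives $(\sigma,\mu,z)=(10,0,0)$, and $(1,0,0)$ gives $(8,0,4)$. Every other projection gives
\begin{equation}\label{eq:other}
 \sigma\le6,\qquad \mu\le2,\qquad z\le2 .
\end{equation}
The \emph{rank} of a set of components is the dimension of the projection of $K$ on their span. If $t$ is generic, \eqref{eq:other} holds on each component of rank two.

\begin{lemma}\label{lem:A3}
For any $t\in K$, the number $N(O)$ is bounded as follows.
\[
\begin{array}{c|cccc}
\text{active components}&0&1&2&\ge3\\\hline
\text{block}&64&16\mu&2(\sigma+\sigma')&49\\
\text{line}&36&6z&18&22
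\end{array}
\]
A line of rank two has $N(O)\le18$. A block of rank two has $N(O)\le39$, and $N(O)\le38$ if two of its components have rank at most one.
\end{lemma}
\begin{proof}
In a block cell, three entries of a vector of $X$ determine the fourth. This gives the first three bounds, since two active components have at most $(\sigma+\sigma')/2$ pairs of opposite heights.

For the other block bounds, let $P$ be the orthogonal projector onto the projection of $\R t$ or of $K$ to the block, and let $r$ be its rank. Let its diagonal $3\times3$ blocks $P_i$ have traces $\theta_i$, and let $o_i$ be the sum of the squares of their off-diagonal entries. Apply Lemma~\ref{lem:ratio} to $1-\gamma x^{\mathsf T}Px$. It gives
\[
 N(O)\le64\bigl((1-\gamma r/4)^2+\gamma^2(r-E)/4\bigr),\qquad
 E=\sum_i\bigl(\|P_i\|^2-\tfrac23o_i\bigr).
\]
The minimum over $\gamma$ is $64/(1+r^2/(4r-4E))$. The diagonal entries of $P_i$ have square sum at least $\theta_i^2/3$, so the $i$th term of $E$ is at least $\|P_i\|^2/3+2\theta_i^2/9$. This is at least $5\theta_i^2/9$ if $P_i$ has rank at most one, and at least $7\theta_i^2/18$ in general. As $\sum\theta_i=r$, Cauchy's inequality gives $E\ge5/36$ for $r=1$, and $E\ge7/18$ for $r=2$. For $r=2$ with two components of rank at most one, it gives $E\ge70/153$. The resulting bounds are $248/5$, $1856/47$ and $15104/389$, with integer parts $49$, $39$ and $38$.

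The row for lines follows from Lemma~\ref{lem:cross} and \eqref{eq:table}. For a line of rank two take $t$ generic. Only the patterns $444$ and $222$ can give more than $18$ axes.

In the pattern $444$, the nonzero projections of weights are $\pm p_1,\pm p_2,\pm p_3$. They span a plane, so they satisfy just one linear relation up to scale. It accounts for at most four vectors, in addition to at most $32$ with three zero heights.

In the pattern $222$, the value $38$ in Lemma~\ref{lem:cross}(c) requires all $Z_{ij}=4$ and a vector with no zero height. The first condition says that each two factors have exactly two pairs of axes with equal nonzero projections. Then some factor has two different nonzero projections $\pm p,\pm p'$, and no other nonzero projection occurs in any factor. The second condition gives a three-term relation among $\pm p,\pm p'$, so the line has rank one, a contradiction.
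\end{proof}

\subsection{Dimension nineteen}
The \emph{support} of $t\in K$ is its set of active components. Summing the table over the Fano plane gives the following bounds, in which the sums run over the support.
\[
\begin{array}{l|l}
\text{two points}&N_0\le154+\sum(4\sigma+32\mu+12z)\le378\\
\text{three noncollinear points}&N_0\le139+\sum(4\sigma+16\mu+6z)\le343\\
\text{a line}&N_0\le64+22+\sum(8\sigma+12z)
\end{array}
\]
So assume that no vector of $K$ has a support of the first two kinds. Let $m$ be the least size of the support of a nonzero vector of $K$.

\paragraph{The case $m\ge5$.}
Every block and every line has rank two. Hence $N_0\le7\cdot39+7\cdot18=399$.

\paragraph{The case $m=4$.}
Every block has rank two. If every line does too, the preceding bound applies. Otherwise some $t$ has support equal to the complement of a line $\ell$. Every other line has $N(O)\le18$, because it either has rank two or meets $\ell$ in a component of rank zero.

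If $\ell$ has rank one, its cell has at most $24$ axes, and the six blocks meeting $\ell$ have at most $38$ each. Thus $N_0\le39+6\cdot38+24+6\cdot18=399$. If $\ell$ has rank zero, the other four components have rank two, as $m=4$. A generic $t$ then gives $N_0\le39+6\cdot24+36+6\cdot18=327$.

\paragraph{The case $m=3$.}
Some $t$ has support a line $\ell$. If all of $K$ is supported on $\ell$, its three components have rank two, and a generic $t$ gives $N_0\le86+3\cdot72$. Otherwise some point outside $\ell$ has positive rank. The three lines through it have rank two, and the block complementary to $\ell$ has at most $49$ axes. Hence
\[
 N_0\le49+22+\sum(8\sigma+6z+18)\le71+3\cdot106=389 .
\]

\paragraph{The case $m=1$.}
Some vector of $K$ is supported on a point $i$. The cells through $i$ then carry at most $64\mu+18z\le164$ axes. There remain three blocks and four lines. Take a generic $t\in K$, and let $j$ be the number of its active components other than $i$. By assumption $j\ne1$.

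If $j=0$, the weights of height zero at $i$ are proportional to each other, so $(\mu,z)$ is $(1,0)$, $(0,2)$ or $(0,0)$. Thus $N_0\le64+3\cdot64+4\cdot36=400$.

For $j\ge2$ we show that the seven remaining cells carry at most $236$ axes. The lines through $i$ divide the other points into three pairs, and the remaining blocks are the unions of two pairs.
\begin{itemize}
\item If $j=2$, the two points form one pair. The total is at most $64+\sum(4\sigma+12z)\le224$, with the sum over these two points.
\item If $j=3$, the blocks have $2,2,2$ or $1,2,3$ active components, and at most one line has none. The total is at most $121+36+3\cdot24=229$.
\item If $j\ge4$, the lines have $1,2,2,3$, or $2,2,2,2$, or $2,2,3,3$, or $3,3,3,3$ active components. The total is at most $3\cdot49+88=235$.
\end{itemize}
This proves Proposition~\ref{prop:six} for $A_3^7$.

\section{The type \texorpdfstring{$D_4^5$}{D4 (five copies)}}\label{sec:D4}
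Identify $D_4^*/D_4$ with $\F_4$. For the glue, take the $32$ hexacode words whose last entry lies in $\F_2$, and delete that entry. The minimum weight is three, and each triple of components supports exactly one word. So there are ten cells. By triality, Lemma~\ref{lem:cross} applies to each with $\nu=4$.

Distinct nonzero classes of $D_4$ pair to $1/2$ modulo $\Z$. Hence two cells sharing exactly one component use the same class on it, and two cells sharing two components use different classes on both. In particular, each nonzero class of each component is used twice.

\subsection{Height bounds}
Here $\rho$ is one or two. Fix a generic $t\in K$. The $24$ minuscule weights of a component form a scaled root system $D_4$. On an active component, those of height zero form a proper parabolic subsystem. It is either $A_3$ or has at most six elements.

In the first case the projection of $t$ is proportional to a root, and we say that the component has \emph{type R}. Then $z=4$ in all three classes, and all nonzero heights have the same absolute value, which we call the \emph{magnitude}. In the second case the three values of $z$ have sum at most six. We say that the component has \emph{type W} if they are $6,0,0$.

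Lemma~\ref{lem:cross} and \eqref{eq:table} give the following bounds on $N(O)$.
\[
\begin{array}{c|c|l}
\text{active components}&\text{bound}&\text{exceptions}\\\hline
0&64&\\
1&8z&\\
2&32&38\text{ for the pattern }66\\
3&34&42\text{ for }666;\ \ 40\text{ for type RRR with equal magnitudes}
\end{array}
\]
For the pattern $444$, note that $Z_{ij}\le4$ unless both components have type R and equal magnitudes. Outside the stated exception this holds for at least two pairs, and Lemma~\ref{lem:cross}(c) gives $2N(O)\le32+16+10+10$.

Let $j$ be the number of active components. We show that $N_0\le364$ except in three situations, each of which has $\rho=1$.

\paragraph{The case $j\ge4$.}
Every cell has at least two active components. Thus $N_0\le340+8n_{666}+4n_{66}+6n_R$, where the last three symbols count the exceptional cells. If all five components have type R and equal magnitudes, then $N_0\le400$. By genericity all nonzero projections of weights then agree up to sign, so $\rho=1$.

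Otherwise $n_R\le4$. If $w$ components have type W, then $3n_{666}+2n_{66}\le2w$. The excess over $340$ is at most $24$ for $w\le1$, at most $8+6$ for $w=2$, and at most $64/3$ for $w=3,4$. For $w=5$ we have $n_{66}=0$ and $n_{666}\le3$. So $N_0\le364$.

\paragraph{The case $j=3$.}
One cell has three active components, with pattern $z_1z_2z_3$. Three cells have one active component, with these same values $z_i$. The other six have two. A component with $z_i\ne0$ lies in no cell of pattern $66$, and any component lies in at most two such cells. If some $z_i\ne6$, we obtain $N_0\le40+6\cdot32+48+48+32=360$.

If the pattern is $666$, then $N_0\le42+192+144=378$. In that case the nonzero heights in the first cell are $\pm h_i$, and the other two classes of component $i$ have heights $\pm h_i/2$. Either the $|h_i|$ are all equal and $\rho=1$, or one of the six cells is empty and $N_0\le346$.

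\paragraph{The case $j=2$.}
The three cells containing both active components use distinct classes, as do the three containing only a given one. Hence $N_0\le64+2\cdot96+38+2\cdot32=358$.

\paragraph{The case $j=1$.}
Unless the active component has type R, we have $N_0\le256+96=352$. For type R we have $\rho=1$ and $N_0\le256+192=448$. If $N_0>400$, the four cells on the inactive components carry at least $209$ axes. The next lemma therefore finishes Proposition~\ref{prop:six} for $D_4^5$.

\subsection{Four cells}
\begin{lemma}
If $\Lambda\subseteq U_0$ and the four cells on some four components carry at least $209$ axes, then \eqref{eq:even} holds.
\end{lemma}
\begin{proof}
Consider a cell with $N(O)>48$. Call a weight $p$ \emph{good} if $2p\in\Lambda$, and let the $i$th factor have $\delta_i$ good axes. Two entries have two completions only when these are good. A given weight occurs in at most $16$ vectors of $X\cap O$. So $2N(O)\le64+16\delta_i$, and all $\delta_i\ge3$.

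Since $2x\in\Lambda$, no $x\in X$ has exactly one entry that is not good. If exactly one $\delta_i$ equals three, this gives $2N(O)\le6\cdot16=96$. If at least two do, it gives $2N(O)\le2\cdot36+3\cdot8=96$. Hence all weights of the cell are good.

The factors therefore map to four-element sets $T_1,T_2,T_3$ in the $2$-torsion of $(D_4^*)^5/\Lambda$, and at least thirteen triples in $T_1\times T_2\times T_3$ sum to zero. So $g+T_2=T_3$ for some $g\in T_1$. If $T_2$ were not a coset of a subgroup, its other translates would meet $T_3$ in at most two points, and there would be at most ten triples. It follows that all three $T_i$ are cosets of one group $V\cong(\Z/2\Z)^2$.

Differences of weights in one class generate $D_4$. Thus each of the three root lattices maps onto $V$. Its kernel contains the vectors $2e_i$ and $e_1+e_2-e_3-e_4$, so it equals $2D_4^*$.

As $64+3\cdot48=208$, two of the four cells have $N(O)>48$. They overlap and cover the four components, so all four root lattices map onto the same $V$. Each induces on $V$ its inner product modulo two, which is the unique nondegenerate alternating form. Let $M$ be the intersection of $\Lambda$ with the span of the four components. Let $M_0\subset D_4^4$ consist of the vectors with images $(g,g,g',g')$. Then $M_0\subseteq M$, and all inner products in $M_0$ are even. It has index four in $M\cap D_4^4$. The latter has index at most eight in $M$, because eight glue words vanish on the fifth component.
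\end{proof}

\section{The four remaining types and completion of the proof}\label{sec:rest}
We label the classes of $A_{v-1}$ by residues modulo $v$. For $D_\nu$ we write $\mathrm v$ for the vector class and $\mathrm s,\mathrm c$ for the two spin classes.

\subsection{The type \texorpdfstring{$A_5^4$}{A5 (four copies)}}
The glue is generated by $(3,3,0,0)$, $(0,0,3,3)$ and twice the tetracode. There are four cells of $540$ axes, with subset sizes $(1,1,2,0)$, $(1,1,0,2)$, $(2,0,1,1)$ and $(0,2,1,1)$. There are two cells of $200$ axes, with sizes $(3,3,0,0)$ and $(0,0,3,3)$. The coefficients in \eqref{eq:ratio} are $2160/(22-\lambda)$ and $1200/(24-\lambda)$, respectively. So $b=5420/11$, and Section~\ref{sec:ratio} gives the following ratios $\Psi(Q)/\|Q\|^2$.
\begin{center}
\begin{tabular}{ll}\toprule
Piece&Ratio\\\midrule
(i), components $1,2$ or $3,4$&$2\cdot216/18+100\cdot9/50=42$\\
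(i), other pairs&$2\cdot216\cdot4/45=192/5$\\
(ii)&$135\,(2/9+2/45)=36$\\
(iii)&$180\cdot2/15+(600/7)/5=288/7$\\
scalars $(1,-1,0,0)$, $(0,0,1,-1)$&$384/11$\\
scalars $(1,1,-1,-1)$&$519/11$\\\bottomrule
\end{tabular}
\end{center}
The three scalar operators are $\Psi$-orthogonal. Hence \eqref{eq:global} holds with $c=48$. It gives $N_0\le396$ for $\rho=1$ and $N_0\le325$ for $\rho=2$.

\subsection{The type \texorpdfstring{$A_7^2D_5$}{A7 A7 D5}}
The glue is generated by $(1,1,\mathrm s)$ and $(4,0,\mathrm v)$. The cells belong to these two words, to $(0,4,\mathrm v)$ and to $(6,2,0)$. The independence numbers of the classes $1,2,4$ of $A_7$ are at most $1,4,14$, and that of $\mathrm v$ is $2$. Fixing all entries but one gives
\[
 N_0\le8\cdot16+70+70+28\cdot4=380 .
\]
This settles $d=19$.

For $d=18$ take $0\ne t\in K$. On an active $A_7$ choose two coordinates where $t$ differs. Exchanging them pairs the forty four-subsets that contain exactly one of them. So at most fifty weights of class $4$ have height zero. If $D_5$ is inactive, one of the two cells using $\mathrm v$ therefore has at most $50$ axes. If $D_5$ is active, each of these cells has at most $(70+50)/2$ axes when its $A_7$ is active, and at most $8\cdot14/2$ otherwise. In all cases $N_0\le360$.

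\subsection{The types \texorpdfstring{$A_9^2$ and $D_6^3$}{A9 A9 and D6 (three copies)}}
These have rank eighteen. For $A_9^2$ the glue is generated by $(1,3)$, and the cells belong to $(1,3)$ and $(3,9)$. Each has a complete graph as one factor and $120$ points in the other, so $N_0\le240$.

For $D_6^3$ the glue is generated by the three cyclic shifts of $(\mathrm s,\mathrm c,0)$. The cells belong to these words and to $(\mathrm v,\mathrm v,\mathrm v)$. An independent set in a spin class is a binary code of length six and distance four, so it has at most four elements. Hence $N_0\le3\cdot64+144=336$.

This completes Proposition~\ref{prop:six}.

\subsection{Sharp constructions and completion of the proof}
\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
By Lemmas~\ref{lem:extension} and~\ref{lem:shadow} we may assume that $U_0$ is zero or lies on Elkies's list. Section~\ref{sec:golay} treats $n=22$. For $n\le21$, Lemma~\ref{lem:units} and Proposition~\ref{prop:six} give $N\le393$ if $d\le17$, and $N\le364+36=400$ if $d=18$. If $d=19$, then $N=N_0$ and the proposition gives the assertion.
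\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lattice of Lemma~\ref{lem:conics} has no totally isotropic subspace of dimension eleven modulo two. By Theorem~\ref{thm:lattice} it has at most $400$ axes, so $C(Y)\le800$. Degtyarev's smooth quartic~\cite{D800} contains $800$ smooth conics.

Theorem~\ref{thm:lattice} also gives $s(19)\le896$. In the model of Section~\ref{sec:golay}, take the vectors $z/\sqrt2$ that vanish at three fixed points and satisfy $\sum z_i\equiv0\pmod4$. They form an integral lattice of rank $19$ with no vector of square one or two. Each of the $28$ hexads avoiding the three points carries $32$ of its vectors, which gives $896$ vectors of square three.
\end{proof}

\section*{Statements and Declarations}
\paragraph{Data and code availability.}
No data or programs are needed. All finite calculations appear in the text.

\section*{AI methodology}
The arguments and the text were produced by an AI system. They have not been refereed or formally verified.

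\end{document}
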